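\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\conv}{conv}

\title{A sharp Lorentzian inequality for the universal Tutte polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The universal Tutte polynomial $\T_n$ of Bernardi, K\'alm\'an and Postnikov specializes to the Tutte polynomial $\T_P$ of every polymatroid $P$ on $n$ elements. We prove that $\T_P(x+1,y)/(x+y)$ is always Lorentzian once homogenized and normalized, and that its coefficients satisfy a stronger inequality of Alexandrov--Fenchel type, with an optimal constant. In particular, the interior and exterior polynomials of all polymatroids, hence of all hypergraphs, are log-concave. The proof is elementary. The same method proves the strong Mason inequality for polymatroids conjectured by Thawinrak. We also give a formula for $\T_n$ as a sum over permutations, and a reciprocity law.
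\end{abstract}

\maketitle

\section{Introduction}

The Tutte polynomial of a matroid has an extension $\T_P(x,y)$ to polymatroids $P\subset\Z^n$, defined by Bernardi, K\'alm\'an and Postnikov \cite{BKP}. It is equivalent to a lattice point invariant of Cameron and Fink \cite{CF}, and it contains the \emph{interior} and \emph{exterior polynomials} of K\'alm\'an \cite{Kal}:
$$I_P(x)=x^n\,\T_P(1/x,1)\quad\text{and}\quad X_P(y)=y^n\,\T_P(1,1/y).$$
The main theorem of \cite{BKP} states that all the $\T_P$ come from a single polynomial $\T_n(x,y,(z_I))$, by substituting the rank function of $P$ for the variables $z_I$. Thus the non-negative integers $t_{i,j}$ defined by
\begin{equation}\label{eq:tij}
\frac{\T_P(x+1,y)}{x+y}=\sum_{i+j\leq n-1}t_{i,j}\,x^iy^j
\end{equation}
depend polynomially on $P$, as mixed volumes do. In this paper we show that they also obey a discrete form of the Alexandrov--Fenchel inequality.

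\smallskip

\noindent\textbf{Inequalities for the Tutte polynomial.}
Our main result, Theorem~\ref{thm:main}, says that the $t_{i,j}$ are the normalized coefficients of a Lorentzian polynomial, and that each of its Hessian matrices still has at most one positive eigenvalue after a corner entry is increased by an explicit amount. For dilated simplices no further increase is possible. One consequence is that the coefficients $h_0,h_1,\ldots$ of $I_P$, or of $X_P$, satisfy
\begin{equation}\label{eq:sharp}
h_k^2-h_{k-1}h_{k+1}\ \geq\ \frac{h_k\,\max(h_k-h_{k-1},0)}{k+1}\qquad\text{for all }k\geq 1.
\end{equation}
In particular they are log-concave and unimodal.

For a matroid, the coefficients of $I_P$ form the $h$-vector of the independence complex. Its log-concavity, conjectured by Dawson, was proved by Huh \cite{Huh} for matroids realizable in characteristic zero, and in general by Ardila, Denham and Huh \cite{ADH} and by Berget, Spink and Tseng \cite{BST}. The last paper has a stronger inequality, which \eqref{eq:sharp} improves in the increasing part of the $h$-vector (Remark~\ref{rk:BST}). The Lorentzian property for matroids is part of a theorem of Berget, Eur, Spink and Tseng \cite{BEST}, who ask how their results extend to polymatroids. These proofs rely on Hodge theory. For general polymatroids, the closest result we know is the unimodality of an initial segment of the coefficients, due to Guan, Jin, Ma and Yang \cite{GJMY}.

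Our proof uses no Hodge theory. We carry out the corank-nullity sum of \cite{BKP} one coordinate at a time, which leads to the deletion-contraction formula of Guan, Jin and K\'alm\'an \cite{GJK}, and we follow a quadratic form through this recurrence. The key identity is modeled on the change of variables used to prove inequalities of Pr\'ekopa and Brascamp--Lieb type \cite{BL}. Inductions on forms with one positive eigenvalue also underlie \cite{ALOV,BH,CP}, and our base case is the computation with parallel classes familiar from \cite{ALOV,BH}.

\smallskip

\noindent\textbf{The strong Mason inequality for polymatroids.}
Let $N_k$ be the number of non-negative independent vectors of a polymatroid having exactly $k$ positive coordinates. Thawinrak \cite{Tha} conjectured that $N_k/\binom nk$ is log-concave, and proved this for Minkowski sums of simplices. For matroids it is the theorem of \cite{ALOV,BH}. The $N_k$ are the coefficients of a particular interior polynomial, and a variant of our argument proves the conjecture in a multivariate form.

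\smallskip

\noindent\textbf{A formula for $\T_n$.}
We also express $\T_n$ as a sum over permutations, directly in the variables $z_I$, and deduce that $\T_n(x,y,(-z_I))=(-1)^n\T_n(1-x,1-y,(z_I))$. This answers two questions in \cite[Section 18]{BKP}.

\medskip

\noindent\textbf{Outline of the paper.}
In Section~\ref{sec:background} we recall the results we need. In Section~\ref{sec:main} we state the main theorem and its consequences. Sections~\ref{sec:partial} and~\ref{sec:forms} set up the recurrence, and Section~\ref{sec:proof} completes the proof. In Section~\ref{sec:Mason} we prove Thawinrak's conjecture, and in Section~\ref{sec:formula} the formula for $\T_n$. Section~\ref{sec:conclusion} lists some open questions.

\medskip

\noindent\textbf{Notation.}
We write $[n]=\{1,\ldots,n\}$ and $t^+=\max(t,0)$. The coordinate vectors are $\be_1,\be_2,\ldots$, and $\bc(I)=\sum_{a\in I}c_a$. We put $\Delta=\conv(\be_1,\ldots,\be_n)$ and $\nabla=-\Delta$. The indicator of a condition is $\one_{\text{condition}}$. The degree of $x^iy^j$ is $i+j$, also for negative exponents. For a symmetric bilinear form $H$ we abbreviate $H(p,p)$ to $H(p)$.

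\section{Background: polymatroids and Lorentzian polynomials}\label{sec:background}

\subsection{Polymatroids}
Let $f\colon2^{[n]}\to\Z$ be submodular, with $f(\varnothing)=0$. The \emph{polymatroid} with \emph{rank function} $f$ is
$$P=\{\,\ba\in\Z^n\mid \ba(I)\leq f(I)\text{ for all }I\subseteq[n],\ \ba([n])=f([n])\,\}.$$
Polymatroids are the same as finite non-empty M-convex sets. The \emph{dual} $-P$ has rank function $f^*(I)=f([n]\setminus I)-f([n])$. For $\bc\in\Z^n$, let
$$\nul(\bc)=\min_{\ba\in P}\sum_i(c_i-a_i)^+\quad\text{and}\quad\cork(\bc)=\min_{\ba\in P}\sum_i(a_i-c_i)^+.$$
Then $\cork(\bc)-\nul(\bc)=f([n])-\bc([n])$, and Edmonds' min-max theorem \cite{Edm} gives
\begin{equation}\label{eq:minmax}
\nul(\bc)=\max_I\big(\bc(I)-f(I)\big),\qquad \cork(\bc)=\max_I\big(-\bc(I)-f^*(I)\big).
\end{equation}

\subsection{The Tutte polynomial}
By \cite[Theorem 10.6]{BKP}, the polynomial $\T_P$ is characterized by
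\begin{equation}\label{eq:corank-nullity}
\T_P\Big(\frac1{1-u},\frac1{1-v}\Big)=\sum_{\bc\in\Z^n}u^{\cork(\bc)}v^{\nul(\bc)}.
\end{equation}
The series converges for $0<u,v<1$. We have $\T_{-P}(x,y)=\T_P(y,x)$, so that $I_P=X_{-P}$. By \cite[Theorem 6.1]{BKP}, there is a unique polynomial $\T_n$ in $x$, $y$ and $(z_I)_{\varnothing\neq I\subseteq[n]}$ which becomes $\T_P$ at $z_I=f(I)$, for every polymatroid $P\subset\Z^n$.

\subsection{Lorentzian polynomials}
Call a real quadratic form, or symmetric matrix, \emph{hyperbolic} if it has at most one positive eigenvalue. This property passes to limits and to subspaces. A form which is non-positive on a hyperplane is hyperbolic. Conversely, a hyperbolic form is non-positive on the orthogonal complement of any vector where it is positive.

A homogeneous polynomial of degree $d$ with non-negative coefficients is \emph{Lorentzian} if its support is M-convex and all its partial derivatives of order $d-2$ are hyperbolic. Br\"and\'en and Huh show that this class is closed under limits and under identification of variables, and that if $\sum_k a_kx^ky^{d-k}$ is Lorentzian, then $a_k/\binom dk$ is log-concave \cite[Theorems 2.10 and 2.25, Example 2.26]{BH}.

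\section{Inequalities for the polymatroid Tutte polynomial}\label{sec:main}

In this section we state the main theorem. Its proof is postponed to Section~\ref{sec:proof}.

\begin{theorem}\label{thm:main}
Let $P\subset\Z^n$ be a polymatroid, and define $t_{i,j}$ by \eqref{eq:tij}.
\begin{enumerate}
\item The following polynomial is Lorentzian:
$$\sum_{i+j+k=n-1}t_{i,j}\,\frac{x^i}{i!}\,\frac{y^j}{j!}\,\frac{w^k}{k!}.$$
\item For all $i,j\geq0$ such that $k:=n-1-i-j\geq2$, the matrix
\begin{equation}\label{eq:matrix}
\begin{pmatrix}
t_{i,j}+\dfrac{(t_{i,j}-t_{i,j+1})^+}{k-1}&t_{i+1,j}&t_{i,j+1}\\[2mm]
t_{i+1,j}&t_{i+2,j}&t_{i+1,j+1}\\
t_{i,j+1}&t_{i+1,j+1}&t_{i,j+2}
\end{pmatrix}
\end{equation}
has at most one positive eigenvalue.
\end{enumerate}
\end{theorem}

Without the fraction in the corner, \eqref{eq:matrix} is the Hessian of a quadratic derivative of the polynomial in (1).

\begin{example}\label{ex:sharp}
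Let $P=m\Delta\cap\Z^n$ with $m\geq1$. Then $t_{i,j}=\binom{n-1}{i}\binom{m+k-1}{k}$, as computed in Example~\ref{ex:simplex}. The first row of \eqref{eq:matrix} is $\frac{m+k-2}{k-1}$ times the last row, so any increase of the corner entry creates a positive definite $2\times2$ principal submatrix. Hence the constant $\frac1{k-1}$ is optimal for all $n$, $i$ and $j$.
\end{example}

\begin{remark}
Let $\mP=\conv(P)$. For the $m$-th dilate of $P$, the Cameron--Fink description \eqref{eq:CF} below gives
$$t_{i,j}=\frac{(n-1)!}{k!}\,V(\mP[k],\nabla[i],\Delta[j])\,m^k+O(m^{k-1}),$$
where $V$ is the mixed volume. After its rows and columns are rescaled, \eqref{eq:matrix} therefore tends to the Alexandrov--Fenchel matrix of $\mP,\nabla,\Delta$. Part (1) alone loses a factor $k/(k-1)$ in this limit.
\end{remark}

\begin{corollary}\label{cor:interior}
Let $\sum_kh_kx^k$ be the interior or the exterior polynomial of a polymatroid. Then $(h_k)$ has no internal zeros and satisfies \eqref{eq:sharp}. In particular it is log-concave and unimodal, and $k\,(h_k/h_{k-1}-1)$ is non-increasing in $k$ as long as $h_{k-1}>0$.
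\end{corollary}

\begin{proof}
By duality it suffices to treat $X_P$, for which $h_k=t_{0,n-1-k}$. There are no internal zeros because the support in Theorem~\ref{thm:main}(1) is M-convex. For $k\geq n-1$ we have $h_{k+1}=0$ and \eqref{eq:sharp} is trivial. For $1\leq k\leq n-2$, take $i=0$ and $j=n-2-k$, and delete the middle row and column of \eqref{eq:matrix}. What remains is hyperbolic with non-negative entries, so its determinant is non-positive:
$$h_{k-1}\Big(h_{k+1}+\frac{(h_{k+1}-h_k)^+}{k}\Big)\leq h_k^2.$$
This gives both $h_{k-1}h_{k+1}\leq h_k^2$ and $(k+1)h_{k-1}h_{k+1}\leq kh_k^2+h_{k-1}h_k$. Together these are \eqref{eq:sharp}, and the second one is the stated monotonicity.
\end{proof}

\begin{remark}\label{rk:BST}
For the $h$-vector of a matroid of corank $c\geq2$, it is shown in \cite[Theorem 1.2]{BST} that
\begin{equation}\label{eq:BST}
h_k^2-h_{k-1}h_{k+1}\geq\frac{(h_k-h_{k-1})(h_{k+1}-h_k)}{c-1}.
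\end{equation}
Corollary~\ref{cor:interior} gives $(k+1)(h_{k+1}/h_k-1)\leq h_1-1\leq c-1$. Hence \eqref{eq:sharp} implies \eqref{eq:BST} whenever $h_{k-1}\leq h_k$. In the decreasing range, \eqref{eq:sharp} is only log-concavity.
\end{remark}

The \emph{root polytope} of a bipartite graph is the convex hull of the vectors $\be_a+\be_b$ over its edges $\{a,b\}$. For a connected graph, its $h^*$-polynomial is the interior polynomial of the associated hypergraphical polymatroid \cite{KP}. We obtain the following.

\begin{corollary}
The $h^*$-vector of the root polytope of every connected bipartite graph satisfies \eqref{eq:sharp}. In particular, it is log-concave and unimodal.
\end{corollary}

For a plane bipartite graph, the same sequence forms the top of the HOMFLY polynomial of the corresponding special alternating link \cite{KM,KP}. Note that log-concavity fails for root polytopes of general directed graphs \cite{HKN}.

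\section{Partial corank-nullity sums}\label{sec:partial}

In this section we study the sum \eqref{eq:corank-nullity} with the first $r$ coordinates held fixed. We fix a polymatroid $P\subset\Z^n$ with rank function $f$.

For $0\leq r\leq n$ and $\bc\in\Z^r$, we define $\nul(\bc)$ and $\cork(\bc)$ by \eqref{eq:minmax}, with $I$ ranging over the subsets of $[r]$. We call $\bc$ \emph{independent} if $\nul(\bc)=0$, and \emph{feasible} if also $\cork(\bc)=0$. The empty vector is feasible. The sets of \emph{loops} and \emph{coloops} of $\bc$ are
\begin{align*}
L(\bc)&=\{\,a\in[r]\mid\nul(\bc+\be_a)=\nul(\bc)+1\,\},\\
C(\bc)&=\{\,a\in[r]\mid\cork(\bc+\be_a)=\cork(\bc)-1\,\}.
\end{align*}
Adding $\be_a$ leaves the nullity unchanged if $a\notin L(\bc)$, and the corank unchanged if $a\notin C(\bc)$. We define two symmetric relations, depending on $\bc$, in which $a=b$ is allowed:
\begin{itemize}
\item $a\parallel b$ if $a,b\notin L(\bc)$ and $\nul(\bc+\be_a+\be_b)=\nul(\bc)+1$;
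\item $a\sim b$ if $a,b\in C(\bc)$ and $\cork(\bc+\be_a+\be_b)=\cork(\bc)-1$.
\end{itemize}

\begin{lemma}\label{lem:local}
Let $\bc\in\Z^r$ and $\bc'\in\Z^{r'}$, where $r\leq r'\leq n$.
\begin{itemize}
\item[(a)] If $c'_a\geq c_a$ for all $a\in[r]$, then $L(\bc)\subseteq L(\bc')$. If $c'_a\leq c_a$ for all $a\in[r]$, then $C(\bc)\subseteq C(\bc')$. The sets $L(\bc)$ and $C(\bc)$ are disjoint.
\item[(b)] The relations $\parallel$ and $\sim$ are transitive.
\item[(c)] If $r<n$, there are integers $m(\bc)\leq M(\bc)$ such that for all $s\in\Z$,
$$\cork(\bc,s)=\cork(\bc)+(m(\bc)-s)^+,\qquad\nul(\bc,s)=\nul(\bc)+(s-M(\bc))^+.$$
They are equal if $r=n-1$. Both are non-increasing in $\bc$, and
$$m(\bc)-m(\bc+\be_a)\leq\one_{a\notin C(\bc)}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Put $\phi(I)=\bc(I)-f(I)$ and $\psi(I)=-\bc(I)-f^*(I)$ for $I\subseteq[r]$. These functions are supermodular. The set $L(\bc)$ is the union of the maximizers of $\phi$, and $C(\bc)$ is the intersection of the maximizers of $\psi$.

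(a) Define $\phi'$ from $\bc'$ in the same way, and let $I$, $I'$ maximize $\phi$, $\phi'$. If $\bc'\geq\bc$ on $[r]$, then
$$\phi'(I\cup I')-\phi'(I')\geq\phi(I)-\phi(I\cap I')\geq0.$$
So $I\cup I'$ maximizes $\phi'$, which proves the first claim. The second follows, because $a\in C(\bc)$ if and only if $a$ is a loop of $-\bc-\be_a$ for $-P$. For $r=n$ the sets $L(\bc)$ and $C(\bc)$ are complementary, since adding $\be_a$ lowers $\cork-\nul$ by exactly one. Extending $\bc$ to a vector in $\Z^n$ gives disjointness in general.

(b) The maximizers of a supermodular function are closed under union and intersection. For $a,b\notin L(\bc)$, we have $a\parallel b$ if and only if some $I$ containing $a$ and $b$ has $\phi(I)=\nul(\bc)-1$. Two such sets, for $a\parallel b$ and $b\parallel b'$, both maximize $\phi(I)+\one_{b\in I}$. Their union then shows that $a\parallel b'$. For $a,b\in C(\bc)$, we have $a\sim b$ if and only if some $I$ avoiding $a$ and $b$ has $\psi(I)=\cork(\bc)-1$. Two such sets, for $a\sim b$ and $b\sim b'$, both maximize $\psi(I)-\one_{b\in I}$. Their intersection shows that $a\sim b'$.

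(c) The formulas follow by separating the sets $I$ which contain $r+1$ from the others. The index $r+1$ is a coloop of $(\bc,s)$ exactly when $s<m(\bc)$, and a loop exactly when $s\geq M(\bc)$. So (a) gives $m\leq M$ and the monotonicity, and complementarity gives $m=M$ for $r=n-1$. Lastly, for very negative $s$,
$$1\geq\cork(\bc,s)-\cork(\bc+\be_a,s)=\one_{a\in C(\bc)}+m(\bc)-m(\bc+\be_a).\qedhere$$
\end{proof}

By (b), for real numbers $p_a$ the sum $\sum_{a\parallel b}p_ap_b$ equals $\sum_K(\sum_{a\in K}p_a)^2$, where $K$ runs over the classes of $\parallel$. In particular it is non-negative. The same holds for $\sim$.

From now on we put
$$\alpha=\frac1y,\qquad\beta=\frac1x,\qquad u=\frac1{1+\beta},\qquad v=1-\alpha.$$
For $x>0$ and $y>1$ we have $\sum_{s\geq1}u^s=x$ and $\sum_{s\geq0}v^s=y$. For $r\leq n-1$ and $\bc\in\Z^r$, define
$$F(\bc)=\frac1{x+y}\sum_{\bc'\in\Z^{n-r}}u^{\cork(\bc,\bc')}\,v^{\nul(\bc,\bc')}.$$
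For the empty vector this is the polynomial \eqref{eq:tij}. Lemma~\ref{lem:local}(a) gives
\begin{equation}\label{eq:shift}
F(\bc+\be_a)=\begin{cases}(1-\alpha)F(\bc)&\text{if }a\in L(\bc),\\ (1+\beta)F(\bc)&\text{if }a\in C(\bc).\end{cases}
\end{equation}
For $r=n-1$, Lemma~\ref{lem:local}(c) gives $F(\bc)=u^{\cork(\bc)}v^{\nul(\bc)}$. For $r\leq n-2$ we have $F(\bc)=\sum_{s\in\Z}F(\bc,s)$. Summing the two geometric tails, with $m=m(\bc)$ and $M=M(\bc)$, we get
\begin{equation}\label{eq:delcon}
F(\bc)=xF(\bc,m)+\sum_{s=m}^{M-1}F(\bc,s)+yF(\bc,M).
\end{equation}
This is a form of the deletion-contraction formula of \cite{GJK}. All the vectors in \eqref{eq:delcon} have the same corank and nullity, so induction gives the following.

\begin{lemma}\label{lem:poly}
Let $\bc\in\Z^r$ and $d=n-1-r\geq0$. Then $F(\bc)$ is $u^{\cork(\bc)}v^{\nul(\bc)}$ times a polynomial in $x,y$ with non-negative coefficients and top homogeneous component $(x+y)^d$.
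\end{lemma}

\section{A recurrence for quadratic forms}\label{sec:forms}

In this section we lift \eqref{eq:delcon} to an identity between quadratic forms.

Let $V_r$ be the real vector space with basis $\zeta,\beta,\alpha,\eta_1,\ldots,\eta_r$, so that $V_r\subset V_{r+1}$. It acts on functions of $\bc\in\Z^r$ by commuting operators: $\zeta$ is the identity, $\beta$ and $\alpha$ multiply by $1/x$ and $1/y$, and $(\eta_aF)(\bc)=F(\bc+\be_a)$. For $p\in V_r$, let $p_a$ be the coefficient of $\eta_a$, and let $J(p)$ be the sum of the coefficients of $\zeta,\eta_1,\ldots,\eta_r$.

Let $d=n-1-r\geq0$. For feasible $\bc\in\Z^r$, define a symmetric bilinear form on $V_r$ by
$$H_\bc(p,p')=(pp'F)(\bc).$$
Every $\bc'\geq\bc$ has corank zero. By Lemma~\ref{lem:poly}, $F(\bc')$ then lies in $\Z[x,y,y^{-1}]$ and has top component $(x+y)^d$. So the values of $H_\bc$ are Laurent polynomials.

For independent $\bc\in\Z^r$, we also define
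$$E_\bc(p,p')=u^{1-\cork(\bc)}\sum_{a,b\in C(\bc)}p_ap'_b\,\big(F(\bc+\be_a+\be_b)-u^{-2}F(\bc)\big).$$

\begin{lemma}\label{lem:E}
For every $p\in V_r$, $E_\bc(p)$ is a Laurent polynomial with non-positive coefficients.
\end{lemma}

\begin{proof}
We use induction on $d$, and we may assume that $p$ is a combination of the $\eta_a$ with $a\in C(\bc)$. Let $a,b\in C(\bc)$.

Suppose $d=0$. If $a\parallel b$, then $b$ is a loop of $\bc+\be_a$, hence not a coloop of it, so $a\sim b$. Therefore
$$E_\bc(\eta_a,\eta_b)=u^{-1}\big(u^{\one_{a\sim b}}v^{\one_{a\parallel b}}-1\big)=-\beta\,\one_{a\sim b}-\alpha\,\one_{a\parallel b},$$
and Lemma~\ref{lem:local}(b) applies.

Suppose $d>0$, and let $m=m(\bc)$, $M=M(\bc)$. By Lemma~\ref{lem:local}, we have $m(\bc+\be_a+\be_b)\geq m-1$ and $M(\bc+\be_a+\be_b)\leq M$, and $a,b\in C(\bc,s)$ for all $s$. We expand $F$ as a sum over $s$ and add up the geometric tails $s\leq m-1$ and $s\geq M$. As $\cork(\bc,m-1)=\cork(\bc)+1$, the result is
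$$E_\bc(p)=xE_{(\bc,m-1)}(p)+\sum_{s=m}^{M-1}E_{(\bc,s)}(p)+yE_{(\bc,M)}(p).$$
All vectors on the right are independent, so the claim follows.
\end{proof}

Let $\bc\in\Z^r$ be feasible, with $r\leq n-2$. We write $m=m(\bc)$, $M=M(\bc)$, $\eta=\eta_{r+1}$, and
$$F_s=F(\bc,s),\qquad H_s=H_{(\bc,s)}\ \ (m\leq s\leq M),\qquad E_s=E_{(\bc,s)}\ \ (s<m).$$
Let $D=\{\,a\in[r]\mid m(\bc+\be_a)=m-1\,\}$. Let $\pi\colon V_r\to V_r$ be the linear map sending $\eta_a$ to $\zeta+\beta$ for $a\in D$ and fixing the other basis vectors. Note that $J(\pi p)=J(p)$.

\begin{lemma}\label{lem:recurrence}
For all $p,p'\in V_r$,
\begin{multline}\label{eq:recurrence}
H_\bc(p,p')=xH_m(\pi p,\pi p')+\sum_{s=m}^{M-1}H_s(p,p')+yH_M(p,p')\\
+E_{m-1}(p,p')+xE_{m-2}(p,p').
\end{multline}
\end{lemma}

\begin{proof}
We have $H_\bc(p,p')=\sum_s(pp'F)(\bc,s)$. The terms $s\geq M$ add up to $yH_M(p,p')$, because $M(\bc')\leq M$ for $\bc'\geq\bc$.

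Let $s<m$. For $\bc'\geq\bc$ we have $\cork(\bc',s)=(m(\bc')-s)^+$, so $C(\bc,s)=D\cup\{r+1\}$. If $b\in[r]\setminus D$, then $b\notin C(\bc',s)$ by Lemma~\ref{lem:local}(a). Taking $s$ very negative shows that $m(\bc'+\be_b)=m(\bc')$ for such $b$. We claim that
\begin{equation}\label{eq:lower}
(pp'F)(\bc,s)=u^{m-s}H_m(\pi p,\pi p')+u^{m-s-1}E_s(p,p').
\end{equation}
It suffices to check this for basis vectors.
\begin{itemize}
\item If $\pi$ fixes $p$ and $p'$, the left side is a monomial times $F(\bc',s)$, where $m(\bc')=m$. Then $F(\bc',s)=u^{m-s}F(\bc',m)$.
\item If $p=\eta_a$ with $a\in D$, and $\pi$ fixes $p'$, the left side is a monomial times $F(\bc'+\be_a,s)$, where $m(\bc')=m$ and $m(\bc'+\be_a)=m-1$. So $a\in C(\bc',s)$, and $F(\bc'+\be_a,s)=(1+\beta)u^{m-s}F(\bc',m)$.
\item If $p=\eta_a$ and $p'=\eta_b$ with $a,b\in D$, then \eqref{eq:lower} is the definition of $E_s$.
\end{itemize}
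Finally, $E_s=E_{m-2}$ on $V_r$ for $s\leq m-2$, because $m(\bc+\be_a+\be_b)\geq m-2$. Summing \eqref{eq:lower} over $s<m$ gives the remaining terms of \eqref{eq:recurrence}.
\end{proof}

\begin{lemma}\label{lem:signs}
Let $\bc\in\Z^r$ be feasible and let $d=n-1-r\geq0$.
\begin{itemize}
\item[(a)] For $a\in[r]$, the coefficients of $F(\bc+\be_a)-vF(\bc)$ are non-negative.
\item[(b)] If $J(p)=0$, the coefficients of $H_\bc(p)$ in degrees at least $d-1$ are non-positive.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on $d$. For $d=0$ the expression in (a) is $0$ or $\alpha$. Moreover $\nul(\bc+\be_a+\be_b)=\one_{a\in L(\bc)}+\one_{b\in L(\bc)}+\one_{a\parallel b}$, whence
$$H_\bc(p)=\big((pF)(\bc)\big)^2-\alpha\sum_{a\parallel b}p_ap_b.$$
If $J(p)=0$, the square has only terms of degree $-2$. This proves (b).

Let $d>0$. Part (b) follows from \eqref{eq:recurrence} and Lemma~\ref{lem:E}. For (a), apply \eqref{eq:recurrence} to $p=\eta_a-\zeta+\alpha$ and $p'=\zeta$. The $E$ terms vanish, and $\pi p$ is $p$ or $\alpha+\beta$. So every term has non-negative coefficients.
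\end{proof}

The next identity lets us move $p$ separately in each term of \eqref{eq:recurrence}.

\begin{lemma}\label{lem:transport}
With the notation of Lemma~\ref{lem:recurrence}, let $p\in V_r$ and $\tau_m,\ldots,\tau_M\in\R$. Put
$$q_-=\pi p+\tau_m\beta,\qquad q_s=p-\tau_s\zeta+\tau_{s+1}\eta\ \ (m\leq s<M),\qquad q_+=p-\tau_M\alpha.$$
Then
\begin{equation}\label{eq:linear}
H_\bc(p,\alpha)=xH_m(q_-,\alpha)+\sum_{s=m}^{M-1}H_s(q_s,\alpha)+yH_M(q_+,\alpha),
\end{equation}
and
\begin{multline}\label{eq:transport}
H_\bc(p)=xH_m(q_-)+\sum_{s=m}^{M-1}\Big(H_s(q_s)-(\tau_{s+1}-\tau_s)^2F_{s+1}\Big)+yH_M(q_+)\\
+E_{m-1}(p+\tau_m\eta)+xE_{m-2}(p).
\end{multline}
\end{lemma}

\begin{proof}
In \eqref{eq:linear}, each $\tau_s$ contributes $\tau_s\alpha F_s$ once with each sign. What is left is \eqref{eq:recurrence} for $p'=\alpha$.

For \eqref{eq:transport}, note that $E_{m-1}(\eta_a,\eta)=(\eta_aF)(\bc,m)-(1+\beta)F_m$ for all $a\in D\cup\{r+1\}$. Hence
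$$xH_m(\pi p,\beta)+E_{m-1}(p,\eta)=(pF)(\bc,m),\qquad xH_m(\beta)+E_{m-1}(\eta)=F_{m+1}-F_m.$$
Also $\alpha F_M=F_M-F_{M+1}$. With $R_s=2\tau_s(pF)(\bc,s)+\tau_s^2(F_{s+1}-F_s)$, expanding the squares gives
\begin{align*}
xH_m(q_-)+E_{m-1}(p+\tau_m\eta)&=xH_m(\pi p)+E_{m-1}(p)+R_m,\\
H_s(q_s)-(\tau_{s+1}-\tau_s)^2F_{s+1}&=H_s(p)+R_{s+1}-R_s,\\
yH_M(q_+)&=yH_M(p)-R_M.
\end{align*}
The $R_s$ cancel in the sum, and \eqref{eq:recurrence} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The optimal constant comes from the following inequality.

\begin{lemma}\label{lem:CS}
Let $\ell,A,B\geq0$ and $\kappa,J,\delta\in\R$. If $\ell A\geq\kappa(J+\delta)^2$ and $B\geq\kappa\delta^2$, then $(\ell+1)(A+B)\geq\kappa J^2$.
\end{lemma}

\begin{proof}
We may assume $\kappa\geq0$. By the Cauchy--Schwarz inequality,
$$(\ell+1)(A+B)\geq(\sqrt{\ell A}+\sqrt B)^2\geq\kappa\,(|J+\delta|+|\delta|)^2\geq\kappa J^2.\qedhere$$
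\end{proof}

To avoid vanishing coefficients, we perturb coefficient extraction. Fix $\eps>0$. For $i,j\in\Z$ and a Laurent polynomial $G$, let
$$\lambda_{i,j}\,G=\sum_{\ell\geq0}\eps^\ell\,[x^{i+\ell}y^j]\,G.$$
Then $\lambda_{i,j}(xG)=\lambda_{i-1,j}G$ and $\lambda_{i,j}(yG)=\lambda_{i,j-1}G$.

\begin{proposition}\label{prop:main}
Let $\bc\in\Z^r$ be feasible and let $d=n-1-r$. Let $i,j\geq0$ be such that $k:=d-i-j\geq1$, and put $\kappa=[x^iy^j]\,vF(\bc)$. If $p\in V_r$ satisfies $\lambda_{i,j}H_\bc(p,\alpha)=0$, then
$$\lambda_{i,j}H_\bc(p)\leq0\quad\text{and}\quad(k-1)\,\lambda_{i,j}H_\bc(p)\leq-\kappa\,J(p)^2.$$
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_{i,j}$ and $J=J(p)$. The Laurent polynomial $H_\bc(p,\alpha)$ is $J\,(x+y)^d/y$ plus terms of degree less than $d-1$. If $k=1$, the hypothesis therefore reads $\binom diJ=0$, and both claims follow from Lemma~\ref{lem:signs}(b).

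We now assume $k\geq2$ and use induction on $d$, in the notation of Lemma~\ref{lem:transport}. For $m\leq s\leq M$ we have $\lambda(\alpha F_s)>0$ by Lemma~\ref{lem:poly}, since $i+j+1\leq d-1$. So we can choose $\tau_m,\ldots,\tau_M$ one after the other so that
$$\lambda\big(xH_m(q_-,\alpha)\big)=0\quad\text{and}\quad\lambda H_s(q_s,\alpha)=0\ \text{ for }m\leq s<M.$$
By \eqref{eq:linear}, also $\lambda(yH_M(q_+,\alpha))=0$. Put $\delta_s=\tau_{s+1}-\tau_s$ and
\begin{align*}
U_-&=-\lambda_{i-1,j}H_m(q_-),&\kappa_-&=[x^{i-1}y^j]\,vF_m,\\
U_s&=-\lambda H_s(q_s)+\delta_s^2\,\lambda F_{s+1},&\kappa_s&=[x^iy^j]\,vF_s,\\
U_+&=-\lambda_{i,j-1}H_M(q_+),&\kappa_+&=[x^iy^{j-1}]\,vF_M.
\end{align*}
By \eqref{eq:transport} and Lemma~\ref{lem:E}, we have $-\lambda H_\bc(p)\geq U_-+\sum_sU_s+U_+$. By \eqref{eq:delcon}, we have $\kappa=\kappa_-+\sum_s\kappa_s+\kappa_+$. It is thus enough to show, for each subscript $*$, that
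\begin{equation}\label{eq:goal}
U_*\geq0\quad\text{and}\quad(k-1)\,U_*\geq\kappa_*J^2.
\end{equation}

\smallskip
\noindent\emph{The middle terms.}
Let $A=-\lambda H_s(q_s)$ and $B=\delta_s^2\,\lambda F_{s+1}$. Since $J(q_s)=J+\delta_s$, the induction hypothesis, with $k-1$ in place of $k$, gives $A\geq0$ and $(k-2)A\geq\kappa_s(J+\delta_s)^2$. Lemmas~\ref{lem:poly} and~\ref{lem:signs}(a) give $\lambda F_{s+1}\geq[x^iy^j]F_{s+1}\geq\kappa_s^+$. Now \eqref{eq:goal} follows from Lemma~\ref{lem:CS}.

\smallskip
\noindent\emph{The lower term.}
We have $J(q_-)=J$. If $i\geq1$, then \eqref{eq:goal} is the induction hypothesis at $(i-1,j)$, where $k$ is unchanged.

If $i=0$, then $\kappa_-=0$ and we only need $U_-\geq0$. Let $q'$ be obtained from $q_-$ by replacing $\beta$ with $\zeta/\eps$. For $G\in\R[x,y,y^{-1}]$ we have $\lambda_{-1,j}G=\eps\lambda_{0,j}G$ and $\lambda_{-1,j}(\beta G)=\lambda_{0,j}G$. Moreover $\lambda_{-1,j}(\beta^2F_m)\leq\eps^{-1}\lambda_{0,j}F_m$, as $F_m$ has non-negative coefficients. Hence
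$$\eps\lambda_{0,j}H_m(q',\alpha)=\lambda_{-1,j}H_m(q_-,\alpha)=0,\qquad\lambda_{-1,j}H_m(q_-)\leq\eps\lambda_{0,j}H_m(q').$$
The last quantity is non-positive by the induction hypothesis at $(0,j)$.

\smallskip
\noindent\emph{The upper term.}
We have $J(q_+)=J$. If $j\geq1$, then \eqref{eq:goal} is the induction hypothesis at $(i,j-1)$.

If $j=0$, then $\kappa_+=-[x^iy^0]F_M\leq0$ and we only need $U_+\geq0$. The form $\lambda_{i,-1}H_M$ takes the positive value $\lambda(\alpha F_M)$ at $\alpha$, and $q_+$ is orthogonal to $\alpha$. So it suffices to show that this form is hyperbolic.

Let $\bc'=(\bc,M)$. By \eqref{eq:shift} and Lemma~\ref{lem:local}(a), the vectors $\eta_a-\zeta+\alpha$ with $a\in L(\bc')$ lie in the kernel of $H_M$. Together with $\zeta$, $\beta$ and the $\eta_a$ with $a\notin L(\bc')$, they span a hyperplane of $V_{r+1}$. On pairs of these spanning vectors, $H_M$ involves a negative power of $y$ only for $(\eta_a,\eta_b)$ with $a\parallel b$ at $\bc'$. In that case
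$$F(\bc'+\be_a+\be_b)=vF(\bc'+\be_a)=vF(\bc'+\be_b).$$
So $F(\bc'+\be_a)$ depends only on the class $K$ of $a$. It is a polynomial $F_K$ with non-negative coefficients, because $\bc'+\be_a$ is feasible. For $p'$ in the hyperplane we get
$$\lambda_{i,-1}H_M(p')=-\sum_K\lambda_{i,0}(F_K)\Big(\sum_{a\in K}p'_a\Big)^2\leq0,$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\bc$ be the empty vector, and put $t^\eps_{i,j}=\lambda_{i,j}F(\bc)$. These numbers are positive for $i,j\geq0$ with $i+j\leq n-1$, and they tend to $t_{i,j}$ as $\eps\to0$. Here $\kappa=t_{i,j}-t_{i,j+1}$. For $k\geq2$, Proposition~\ref{prop:main} shows that the forms
$$\lambda_{i,j}H_\bc\quad\text{and}\quad\lambda_{i,j}H_\bc+\frac{\kappa^+}{k-1}\,J^2$$
on $V_0$ are non-positive on a hyperplane, hence hyperbolic. In the basis $\zeta,\beta,\alpha$, the second one tends to \eqref{eq:matrix}. This proves (2).

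The first one is the Hessian, in the variables $w,x,y$, of the derivative $\partial_x^i\partial_y^j\partial_w^{k-2}$ of the polynomial in (1) with $t^\eps$ in place of $t$. That polynomial has full support, so it is Lorentzian. Letting $\eps\to0$ proves (1).
\end{proof}

\begin{remark}
The numbers $t^\eps_{0,j}$ are the coefficients of $\T_P(1+\eps,y)/(\eps+y)$. So the proof also shows that $\T_P(x_0,y)$ has log-concave coefficients for every real $x_0\geq1$.
\end{remark}

\section{The strong Mason inequality for polymatroids}\label{sec:Mason}

In this section the rank function $f$ is non-decreasing. Let $Q$ be the set of independent vectors in $\Z_{\geq0}^n$. For $S\subseteq[n]$, let $N_S$ be the number of vectors in $Q$ with support $S$, and let $N_k=\sum_{|S|=k}N_S$. The polynomial $\sum_kN_kx^k$ is the \emph{support enumerator} of \cite{Tha}. It is the interior polynomial of the polymatroid $\{\,(-\bc([n]),\bc)\mid\bc\in Q\,\}$, although we will not use this.

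\begin{theorem}\label{thm:Mason}
The polynomial
$$Z_Q(w,\xi_1,\ldots,\xi_n)=\sum_{S\subseteq[n]}N_S\,w^{|S|}\prod_{a\notin S}\xi_a$$
is Lorentzian. Consequently the sequence $N_k/\binom nk$ is log-concave.
\end{theorem}

The second statement is the conjecture of \cite{Tha}. For the proof, fix $0<\eps<1$. For $\bc\in\Z^n$ and $0\leq r\leq n$, let
$$g_r(\bc)=\sum_{s_1,\ldots,s_r\geq0}\eps^{\nul(\bc+s_1\be_1+\cdots+s_r\be_r)}.$$
The series converges since $\nul(\bc)\geq\bc([n])-f([n])$. Let $\kappa_r(\bc)$ be the number of its terms with exponent zero, which is its limit as $\eps\to0$. We now let $p$ be a real combination of the identity $\zeta$ and the shifts $(\sigma_ag)(\bc)=g(\bc-\be_a)$. We write $p_a$ for the coefficient of $\sigma_a$, and $J(p)$ for the sum of all the coefficients.

\begin{lemma}\label{lem:Mason}
If $(pg_r)(\bc)=0$, then $(p^2g_r)(\bc)\leq0$ and $r\,(p^2g_r)(\bc)\leq-\kappa_r(\bc)J(p)^2$.
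\end{lemma}

\begin{proof}
Suppose $r=0$. Let $C$ and $\sim$ refer to the vector $-\bc$ and the polymatroid $-P$. By Lemma~\ref{lem:local}(a),
$$\nul(\bc-\be_a-\be_b)=\nul(\bc)-\one_{a\in C}-\one_{b\in C}+\one_{a\sim b}.$$
Hence, at $\bc$,
$$p^2g_0=\frac{(pg_0)^2}{g_0}-(\eps^{-2}-\eps^{-1})\,g_0\sum_{a\sim b}p_ap_b\leq0.$$
If $\kappa_0(\bc)\neq0$, then $\bc$ and all the $\bc-\be_a$ are independent, so $J(p)=(pg_0)(\bc)=0$.

Suppose $r\geq1$. Put $g=g_{r-1}$, $\bc_s=\bc+s\be_r$, $G_s=g(\bc_s)$ and $\mu_s=(pg)(\bc_s)$. By hypothesis $\sum_{s\geq0}\mu_s=0$. Let $\tau_{-1}=0$, and for $s\geq0$ let
$$\tau_s=-(\mu_0+\cdots+\mu_s)/G_s,\qquad\delta_s=\tau_s-\tau_{s-1},\qquad q_s=p+\tau_s\zeta-\tau_{s-1}\sigma_r.$$
Then $(q_sg)(\bc_s)=0$ and $J(q_s)=J(p)+\delta_s$. With $R_s=2\tau_s\mu_s+\tau_s^2(G_s-G_{s-1})$, we have
$$(q_s^2g)(\bc_s)-\delta_s^2G_{s-1}=(p^2g)(\bc_s)+R_s-R_{s-1}.$$
By submodularity, $r$ is a loop of every vector whose $r$-th coordinate is at least $f(\{r\})$. So $G_s$ and $\mu_s$ are eventually geometric with ratio $\eps$. It follows that $\tau_s$ is eventually constant and $R_s\to0$. Summing over $s$ gives
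$$(p^2g_r)(\bc)=\sum_{s\geq0}\Big((q_s^2g)(\bc_s)-\delta_s^2G_{s-1}\Big).$$
Now $G_{s-1}\geq G_s\geq\kappa_{r-1}(\bc_s)$ and $\sum_{s\geq0}\kappa_{r-1}(\bc_s)=\kappa_r(\bc)$. The induction hypothesis and Lemma~\ref{lem:CS}, with $\ell=r-1$, complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mason}]
The sets $S$ with $N_S>0$ are those whose indicator vector lies in $Q$. They are the independent sets of a matroid \cite{Edm}, so the support of $Z_Q$ is M-convex. The derivative $\partial_{\xi_a}Z_Q$ is the analogous polynomial for the restriction of $f$ to $[n]\setminus\{a\}$. By induction on $n$, it remains to show for $n\geq2$ that $\partial_w^{n-2}Z_Q$ is hyperbolic. Let
$$N=N_{[n]},\qquad A=\sum_aN_{[n]\setminus\{a\}}\,\xi_a,\qquad B=\sum_{a\neq b}N_{[n]\setminus\{a,b\}}\,\xi_a\xi_b.$$
With $\xi_0=(n-1)w$, this derivative is a positive multiple of
\begin{equation}\label{eq:quadric}
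\frac n{n-1}\,N\xi_0^2+2\xi_0A+B.
\end{equation}

Take $\bc=(1,\ldots,1)$ and $p=\xi_0\zeta+\sum_a\xi_a(\sigma_a-\zeta)$, so that $J(p)=\xi_0$. As $\eps\to0$,
$$(pg_n)(\bc)\to N\xi_0+A,\qquad(p^2g_n)(\bc)\to N\xi_0^2+2\xi_0A+B.$$
There is no term $\xi_a^2$ because $f$ is non-decreasing, so that changing a coordinate from $-1$ to $0$ does not affect independence.

If $N=0$, then \eqref{eq:quadric} is a limit of forms which are hyperbolic by Lemma~\ref{lem:Mason}. If $N>0$, fix $\xi_1,\ldots,\xi_n$ and choose $\xi_0$ so that $(pg_n)(\bc)=0$. Then $\xi_0\to-A/N$, and Lemma~\ref{lem:Mason} yields $B\leq\frac{n-1}nA^2/N$. This says that \eqref{eq:quadric} is non-positive on the hyperplane $\xi_0=-\frac{n-1}nA/N$.

Thus $Z_Q$ is Lorentzian. Setting all the $\xi_a$ equal gives the last assertion.
\end{proof}

\section{Formula for the universal Tutte polynomial}\label{sec:formula}

In this section we derive a formula for $\T_n$ from Brion's theorem. The substitution in the proof is the one behind the exceptional Riemann--Roch formula of \cite{BEST}, where the matroid case is treated. For a permutation $w\in S_n$, let $w[k]=\{w(1),\ldots,w(k)\}$. We put $z_\varnothing=0$.

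\begin{theorem}\label{thm:formula}
For any distinct real numbers $\theta_1,\ldots,\theta_n$,
$$\frac{\T_n(x+1,y,(z_I))}{x+y}=[q^{n-1}]\sum_{w\in S_n}\frac{\prod_{k=1}^n(1-q\theta_{w(k)})^{z_{w[k-1]}-z_{w[k]}}}{(1+xq\theta_{w(n)})\,(1-yq\theta_{w(1)})\,\Theta_w},$$
where $\Theta_w=\prod_{k<n}(\theta_{w(k)}-\theta_{w(k+1)})$. Moreover,
$$\T_n(x,y,(-z_I))=(-1)^n\,\T_n(1-x,1-y,(z_I)).$$
\end{theorem}

\begin{proof}
The right side of the first identity is a polynomial $\Phi(x,y,z)$. By the uniqueness of $\T_n$, it suffices to verify the identity at the rank function $f$ of a polymatroid $P$. Let $\mP=\conv(P)$. By \cite[Theorem 13.2]{BKP}, there are numbers $c_{i,j}$ such that
\begin{equation}\label{eq:CF}
\begin{gathered}
|(\mP+s\nabla+t\Delta)\cap\Z^n|=\sum_{i,j}c_{i,j}\binom si\binom tj\quad\text{for }s,t\in\Z_{\geq0},\\
\frac{\T_P(x+1,y)}{x+y}=\sum_{i,j}c_{i,j}\,x^i(y-1)^j.
\end{gathered}
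\end{equation}
Let $\ba^w$ be the vertex of $\mP$ with $a^w_{w(k)}=f(w[k])-f(w[k-1])$. Brion's formula \cite{Bri}, for the braid fan (which refines the normal fan of $\mP$), reads
$$\sum_{\ba\in P}T^{\ba}=\sum_{w\in S_n}\frac{T^{\ba^w}}{\prod_{k<n}(1-T_{w(k+1)}/T_{w(k)})}.$$
Substitute $T_a=1/(1-q\theta_a)$, so that $1-T_b/T_a=q(\theta_a-\theta_b)T_b$. Multiplying by $T_1\cdots T_n$ and taking constant terms in $q$ gives
$$|P|=[q^{n-1}]\sum_w T^{\ba^w}\,T_{w(1)}/\Theta_w.$$
Adding $s\nabla+t\Delta$ to $\mP$ multiplies the term of $w$ by $(1-q\theta_{w(n)})^s\,T_{w(1)}^t$. Expand this factor in the $\binom si\binom tj$, and replace these by $x^i(y-1)^j$. It becomes
$$\frac1{1+xq\theta_{w(n)}}\cdot\frac{1-q\theta_{w(1)}}{1-yq\theta_{w(1)}},$$
and \eqref{eq:CF} gives the first identity.

Let $z^*_I=z_{[n]\setminus I}-z_{[n]}$. Reversing each permutation in the sum shows that $\Phi(x,y,z^*)=(-1)^{n-1}\Phi(-y,-x,-z)$. Since $\T_n(x+1,y,z^*)=\T_n(y,x+1,z)$ by duality, we get $\T_n(y,x+1,z)=(-1)^n\T_n(1-y,-x,-z)$. This is the second identity.
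\end{proof}

\begin{example}\label{ex:simplex}
For $P=m\Delta\cap\Z^n$ the numerator in Theorem~\ref{thm:formula} is $(1-q\theta_{w(1)})^{-m}$. Hence $t_{i,j}=\binom{m+k-1}k\,t_{i,j+k}$, where $k=n-1-i-j$. By Lemma~\ref{lem:poly}, the last factor is $\binom{n-1}i$.
\end{example}

\section{Concluding remarks and questions}\label{sec:conclusion}

We end with three statements that we have not been able to obtain by this method.

\subsection{The decreasing range}
Does \eqref{eq:BST} have an analogue for polymatroids in the range where the coefficients of $I_P$ decrease?

\subsection{A fourth variable}
For matroids, the theorem of \cite{BEST} concerns a homogeneous polynomial in four variables, and Theorem~\ref{thm:main}(1) corresponds to setting one of them equal to zero. Is there a four-variable version of the corrected matrix \eqref{eq:matrix}?

\subsection{Concavity in the rank function}
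Let $f$, $g$ and $(f+g)/2$ be integer submodular functions. Is it true that
$$\T_n\big(1,1,(f+g)/2\big)^2\geq\T_n(1,1,f)\,\T_n(1,1,g)\,?$$
This would be a Brunn--Minkowski inequality for the number of bases of a polymatroid.

\end{document}
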